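\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}}

\title{The planar Furstenberg set estimate via sumsets of scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of the theorem of Ren and Wang that an $(s,t)$-Furstenberg set in $\R^2$ has Hausdorff dimension at least $\min\{s+t,\frac{3s+t}{2},s+1\}$, and of its discretized form. The proof uses no sum-product or projection theorem and no Fourier analysis. Elementary entropy inequalities reduce the problem to a variant of Mann's $\alpha+\beta$ theorem, applied to sets of scales.
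\end{abstract}

\maketitle

\section{Introduction}

Let $s\in(0,1]$ and $t\in(0,2]$. A set $E\subset\R^2$ is an \emph{$(s,t)$-Furstenberg set} if the lines $\ell$ with $\dim_H(E\cap\ell)\ge s$ form a set of Hausdorff dimension at least $t$ in the space of affine lines. No measurability is assumed.

The question of how small such a set can be was recorded, for $t=1$, by Wolff \cite{Wolff}, together with a lattice example that suggested the answer. The range $t\le s$ was settled by Lutz--Stull \cite{LS} and H\'era--Shmerkin--Yavicoli \cite{HSY}, and the range $s+t\ge2$ by Fu--Ren \cite{FR}. In the remaining range, the first gains over the elementary bounds came from discretized sum-product theory, through work of Katz--Tao \cite{KT}, Bourgain \cite{B03} and Orponen--Shmerkin \cite{OS1}. Orponen and Shmerkin \cite{OS2} then obtained the sharp bound for almost AD-regular families of lines, and Ren and Wang \cite{RW} deduced the general case.

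\begin{theorem}[Ren--Wang]\label{thm:Furstenberg}
If $s\in(0,1]$, $t\in(0,2]$ and $E\subset\R^2$ is an $(s,t)$-Furstenberg set, then
\[
\dim_H E\ge\min\Big\{s+t,\frac{3s+t}{2},s+1\Big\}.
\]
\end{theorem}

In this paper we prove Theorem~\ref{thm:Furstenberg} from first principles. The only results that we quote are Frostman's lemma and textbook properties of Shannon entropy.

\subsection{The discretized estimate}
The applications to orthogonal projections and to sum-product estimates in \cite{RW} rest on a stronger statement at a single scale, \cite[Theorem 4.1]{RW}. We prove this as well.

Let $\delta$ be a negative power of $2$. A nonempty finite family of dyadic $\delta$-squares is a \emph{$(\delta,s,C)$-set} if each ball of radius $r\in[\delta,1]$ meets at most a proportion $Cr^s$ of its members. A \emph{dyadic $\delta$-tube} is the union of the lines $y=ax+a'$ as $(a,a')$ runs over a dyadic $\delta$-square meeting $[-1,1]\times\R$. A family of tubes is a $(\delta,s,C)$-set if the corresponding family of squares is.

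\begin{theorem}[Ren--Wang]\label{thm:tubes}
Given $s\in(0,1]$, $t\in(0,2]$ and $\eps>0$, there are $\eta,\delta_0>0$ with the following property for $\delta<\delta_0$. Let $\cP$ be a $(\delta,t,\delta^{-\eta})$-set of squares in $[0,1)^2$. For each $Q\in\cP$, let $\cT(Q)$ be a $(\delta,s,\delta^{-\eta})$-set of at least $M$ tubes meeting $Q$. Then
\[
\Big|\bigcup_{Q\in\cP}\cT(Q)\Big|\ge\delta^{-\min\{t,\frac{s+t}{2},1\}+\eps}M.
\]
\end{theorem}

\subsection{Roadmap}
The known proof runs through several papers. Bourgain's projection theorem \cite{B03,B10} gives an $\eps$-improved Furstenberg estimate \cite{OS1}, which is bootstrapped to a sharp radial projection theorem \cite{OSW}. That theorem yields the $ABC$ sum-product theorem and then the almost AD-regular case \cite{OS2}. Finally, \cite{RW} treats semi-well spaced sets by the high-low method of \cite{GSW}, and combines the two cases by a multiscale decomposition. The first link now has simpler proofs \cite{GKZ,ORSW}, and the whole argument is surveyed in \cite{Guth}. We know of no earlier proof that avoids this chain.

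Our argument uses none of these results. Take a random point $p=(x,y)$ on a random line $\ell$ of slope $\theta$. Both theorems follow from a lower bound for the mutual information $I(p;\ell)$, Theorem~\ref{thm:main}. Write numbers in a large fixed base $R$. Let $A$ be the set of positions at which the next digit of $x$ is hard to guess from $\ell$ and the earlier digits. Let $B$ be the corresponding set for $\theta$, given $p$. The proof has three parts.
\begin{itemize}
\item For most $(a,b)\in A\times B$, the height of $p$ above a nearby line has an almost uniform digit at position $a+b$ (Proposition~\ref{prop:key}). The reason is that sliding the point by $R^{-a}$, turning the line by $R^{-b}$, sliding back and turning back produces a vertical translation by $R^{-a-b}$.
\item Each position with an almost uniform digit contributes almost $\log R$ to $I(p;\ell)$ (Lemma~\ref{lem:information}). This is the chain rule.
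\item If $A$ and $B$ have densities at least $\alpha>0$ and $\beta>0$ in all initial intervals, then the sums $a+b$ occupy a proportion of essentially at least $\min\{\alpha+\beta,1\}$ of the positions (Lemma~\ref{lem:Mann}). This is a version of Mann's theorem \cite{Mann} that tolerates a few missing pairs.
\end{itemize}
Thus a Frostman condition plays the role of Schnirelmann density, and the sharp exponent comes from Mann's inequality. In the lattice example, $A$ and $B$ are initial intervals.

\subsection{Related ideas}
Several ingredients have precedents. The principle that approximate translation invariance forces full branching underlies \cite{B03,B10} and the inverse theorems of Hochman \cite{Hochman} and Shmerkin \cite{Shmerkin}; Lemma~\ref{lem:translation} is a very simple instance. Orponen \cite{O1} used this principle to obtain a non-sharp $ABC$ theorem. It also lies behind the recent optimal estimates for spread-out configurations \cite{OS3,CSWZ}, where, roughly speaking, one of our two sets of scales is everything. Product structure inside thin rectangles is central to \cite{OS1,OS2}, and the two-parameter family of cells in Section~\ref{sec:key} is a version of the phase space rectangles of Cohen, Pohoata and Zakharov \cite{CPZ}. Information-theoretic methods were applied to these problems in \cite{LS,MO}. Finding near-independence at most scales by a telescoping sum is a standard device; compare \cite{Hochman,Tao1}. In Section~\ref{sec:Mann} we use Dyson's transform \cite{Dyson} and a convolution identity from Pollard's work \cite{Pollard}. Stopping the transform when one set reaches a prescribed size is borrowed from the treatment of Kneser's inequality in \cite{Tao2}.

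\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes notation and records two simple lemmas. Section~\ref{sec:pigeon} produces the sets $A$ and $B$. Section~\ref{sec:main} states the entropy form of the theorem, derives Theorems~\ref{thm:Furstenberg} and~\ref{thm:tubes} from it, and proves it assuming Proposition~\ref{prop:key} and Lemma~\ref{lem:Mann}. These two statements are proved in Sections~\ref{sec:key} and~\ref{sec:Mann}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$. Throughout, $m$ is a large integer and $R=2^m$. The constants in $\lesssim$ and $O(\cdot)$ are absolute unless we say otherwise; in particular, they never depend on $m$. For $S\subset\Z$ we write $S(u)=|S\cap[0,u)|$.

For a real random variable $Z$ and $c\in\Z$, let
\[
Z_c=R^{-c}\lfloor R^cZ\rfloor .
\]
Then $Z_c$ determines $Z_{c-1}$. If $Z\in[0,1)$, then $Z_c=0$ for $c\le0$.

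\begin{definition}[Random incidences]
A \emph{$\delta$-incidence} is a pair of random variables $p=(x,y)$ and $\ell=(\theta,v)$, each taking finitely many values in $[0,1)\times\R$, such that always
\[
|y-\theta x-v|\le\delta.
\]
It is a \emph{$(\delta,s,t,C)$-incidence} if, for every $r\in[\delta,1]$, every interval $J$ of length $r$ and every axis-parallel square $Q$ of side $r$,
\[
\PP(x\in J\mid\ell)\le Cr^s\qquad\text{and}\qquad\PP(\ell\in Q)\le Cr^t.
\]
We write $\ell_k=(\theta_k,v_k)$.
\end{definition}

Let $\cH^u_\infty$ denote $u$-dimensional Hausdorff content.

\begin{lemma}\label{lem:Frostman}
Let $d\in\{1,2\}$, $u>0$ and $\delta>0$. Any set $S\subset[0,1]^d$ with $\cH^u_\infty(S)\ge c>0$ carries a finitely supported probability measure that gives mass $\lesssim_u r^u/c$ to every cube of side $r\ge\delta$.
\end{lemma}

\begin{proof}
Let $S'$ be the union of the closed cubes of the $\delta$-grid that meet $S$. This set is compact. By Frostman's lemma \cite[Theorem 8.8]{Mattila}, it carries a measure of mass $\gtrsim_u c$ that gives mass at most $r^u$ to every ball of radius $r$. Move the mass of each cube to a point of $S$ in that cube, and normalize.
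\end{proof}

\subsection{Entropy of digits}
We write $H$ for Shannon entropy and $I$ for mutual information. We use the chain rules and the data processing inequalities for entropy, mutual information and relative entropy, and the following two facts; see \cite{CT}.
\begin{itemize}
\item \emph{Pinsker's inequality.} The expected $\ell^1$-distance between the law of $U$ given $(V,F)$ and the law of $U$ given $F$ is $\lesssim I(U;V\mid F)^{1/2}$.
\item \emph{Fano's inequality.} If $U$ has at most two possible values given $F$, and agrees with a function of $F$ outside an event of probability at most $\pi\le\frac12$, then $H(U\mid F)\lesssim\pi\log(1/\pi)$.
\end{itemize}
The entropy of the digit of $Z$ at position $c$, given $F$, is
\[
H_c(Z\mid F):=H(Z_c\mid Z_{c-1},F)=H(Z_c\mid F)-H(Z_{c-1}\mid F)\in[0,m].
\]
Further conditioning can only decrease it.

Suppose that $|Z'-Z-\phi(F)|\lesssim R^{-c}$ for some function $\phi$. Given $F$, each of $Z_c$ and $Z'_c$ then leaves $O(1)$ possibilities for the other. So one may replace the other, at a cost of $O(1)$, in any entropy conditioned on $F$. The same holds at position $c-1$, and therefore
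\begin{equation}\label{eq:stable}
H_c(Z'\mid F)=H_c(Z\mid F)+O(1).
\end{equation}
For an $R^{-n}$-incidence and $0\le k\le n$ we have $v=y-\theta_kx+O(R^{-k})$. Hence $H(v_k\mid\theta_k,p)=O(1)$, and
\begin{equation}\label{eq:I}
I(p;\ell_k)=H(\ell_k)-H(\theta_k\mid p)+O(1).
\end{equation}

We write $\tau_hf=f(\cdot-h)$ for the translate of a function $f$.

\begin{lemma}\label{lem:translation}
Let $Z$ be a bounded real random variable with density $f$. Suppose that $\|f-\tau_hf\|_1\le R^{-5}$ for some $h$ with $R^{-2}\le|h|\le1$. Then $H_c(Z)\ge m-O(1)$ for $c\in\{-1,0\}$.
\end{lemma}

\begin{proof}
Let $J=\lceil R^{1-c}/|h|\rceil\le R^4$, and let $Z'=Z+jh$, where $j$ is uniform on $\{0,\dots,J-1\}$ and independent of $Z$. Given $Z$, the variable $Z'_{c-1}$ has at most two values, and each value of $Z'_c$ has probability at most $(R^{-c}/|h|+1)/J\le2/R$. Thus $H_c(Z')\ge H_c(Z'\mid Z)\ge m-2$.

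The densities of $Z$ and $Z'$ are at $L^1$-distance at most $JR^{-5}\le1/R$. So the two laws have a coupling in which $Z\ne Z'$ with probability at most $1/R$. Conditioning on the indicator of $\{Z=Z'\}$ changes each of $H_c(Z)$ and $H_c(Z')$ by at most $1$, and afterwards they differ by at most $m/R\le1$.
\end{proof}

\begin{remark}
This lemma is where the proof distinguishes $\R$ from $\mathbb C$: the multiples of one small real number fill up an interval at a coarser scale. Some such step is necessary, since $\R^2\subset\mathbb C^2$ violates the complex analogue of Theorem~\ref{thm:Furstenberg}.
\end{remark}

\section{Pigeonholing}\label{sec:pigeon}

We condition once, so that the positions at which $x$ and $\theta$ branch are no longer random.

\begin{definition}
Let $G(U\mid F)=\EE\max_u\PP(U=u\mid F)$. This is the largest probability with which a function of $F$ can guess $U$. For a random incidence and integers $a,b\ge0$, put
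\[
q_a=G(x_{a+1}\mid x_a,\ell),\qquad r_b=G(\theta_{b+1}\mid\theta_b,p).
\]
\end{definition}

\begin{lemma}\label{lem:pigeonhole}
Let $(p,\ell)$ be an $(R^{-n},s,t,2^n)$-incidence, $n\ge1$. There are sets $A,B\subset\{0,\dots,n-1\}$ and an event $\Omega$ of positive probability with the following properties, where primes denote quantities computed under $\PP'=\PP(\cdot\mid\Omega)$.
\begin{enumerate}
\item\label{it:transfer} $I(p;\ell)\ge(1-2^{-n})I'(p;\ell)-2n$.
\item\label{it:guess} $\sum_{a\in A}q'_a+\sum_{b\in B}r'_b\lesssim n/\sqrt m$.
\item\label{it:A} $A(k)\ge sk-O(n/\sqrt m)$ for $0\le k\le n$.
\item\label{it:B} $\frac1mI'(p;\ell_k)\ge tk-B(k)-O(n/\sqrt m)$ for $0\le k\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each outcome, record the set of $a\in[0,n)$ for which the value of $x_{a+1}$ has probability at most $2^{-\sqrt m}$ given the values of $x_a$ and $\ell$. Record also the set of $b\in[0,n)$ for which the value of $\theta_{b+1}$ has probability at most $2^{-\sqrt m}$ given the values of $\theta_b$ and $p$. Call this pair of sets the \emph{type} of the outcome.

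There are at most $4^n$ types, so those of probability less than $8^{-n}$ have total probability at most $2^{-n}$. Among the other types, let $(A,B)$ be one conditioned on which $p$ and $\ell$ have the least mutual information. Let $\Omega$ be the event that this type occurs. Then \eqref{it:transfer} follows from $I(p;\ell\mid\text{type})\le I(p;\ell)+2n$.

The relative entropy of $\PP'$ with respect to $\PP$ is $\log(1/\PP(\Omega))\le3n$. By the chain rule,
\[
\sum_{a=0}^{n-1}\EE'\,D_{\mathrm{KL}}\big(\PP'(x_{a+1}\in\cdot\mid x_a,\ell)\,\big\|\,\PP(x_{a+1}\in\cdot\mid x_a,\ell)\big)\le3n.
\]
Let $a\in A$, and fix a value of $(x_a,\ell)$ that occurs on $\Omega$. Suppose that the likeliest value of $x_{a+1}$ under the first law has probability $u$. This value occurs on $\Omega$, so its probability under the second law is at most $2^{-\sqrt m}$. Merging all the other values into one, we see that the relative entropy is at least $u\sqrt m-1$. Hence $\sum_{a\in A}(q'_a\sqrt m-1)\le3n$. The same argument applies to $B$, which proves \eqref{it:guess}.

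On $\Omega$, once $x_a$ and $\ell$ are given, $x_{a+1}$ has at most $R$ values, and at most $2^{\sqrt m}$ values if $a\notin A$. So, given $\ell$, the variable $x_k$ has at most $R^{A(k)}2^{n\sqrt m}$ values on $\Omega$. Under $\PP$, each has conditional probability at most $2^nR^{-sk}$. Thus
\[
8^{-n}\le\PP(\Omega)\le R^{A(k)-sk}\,2^{n\sqrt m+n},
\]
which gives \eqref{it:A}. The same count for $\theta$ gives $H'(\theta_k\mid p)\le mB(k)+n\sqrt m$. Each value of $\ell_k$ has $\PP'$-probability at most $16^nR^{-tk}$, so $H'(\ell_k)\ge mtk-4n$. Now \eqref{it:B} follows from \eqref{eq:I}.
\end{proof}

\section{Main theorem on random incidences}\label{sec:main}

\begin{theorem}\label{thm:main}
Given $s\in(0,1]$, $t\in(0,2]$ and $\eps>0$, there are $\eta,\delta_0>0$ such that every $(\delta,s,t,\delta^{-\eta})$-incidence with $\delta<\delta_0$ satisfies
\[
I(p;\ell)\ge\Big(\min\Big\{t,\frac{s+t}{2},1\Big\}-\eps\Big)\log\frac1\delta .
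\]
\end{theorem}

We first derive the two theorems of the introduction. The first derivation is the usual covering argument; compare \cite[Lemma 3.3]{HSY}.

\begin{proof}[Proof of Theorem~\ref{thm:Furstenberg} given Theorem~\ref{thm:main}]
Fix $0<s'<s$, $0<t'<t$ and a small $\eps>0$. By countable stability of Hausdorff dimension and an affine change of coordinates, we may assume the following. There are $c>0$ and $\cL\subset[0,1)^2$ with $\cH^{t'}_\infty(\cL)\ge c$ such that
\[
\cH^{s'}_\infty\{u\in[0,1):(u,\theta u+v)\in E\}\ge c\qquad\text{for all }(\theta,v)\in\cL.
\]
Cover $E$ by dyadic squares of side at most $2^{-k_0}$, and let $\cQ_k$ consist of those of side $2^{-k}$. By subadditivity of content, each $\ell=(\theta,v)\in\cL$ has an index $k\ge k_0$ for which
\[
S_\ell=\Big\{u\in[0,1):(u,\theta u+v)\in\bigcup\cQ_k\Big\}
\]
satisfies $\cH^{s'}_\infty(S_\ell)\ge c/(2k^2)$. By subadditivity again, a single $k$ serves for all $\ell$ in a set $\cL'\subset\cL$ with $\cH^{t'}_\infty(\cL')\ge c/(2k^2)$.

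Put $\delta=2^{-k}$. Using Lemma~\ref{lem:Frostman}, choose $\ell\in\cL'$ at random, and then $u\in S_\ell$ at random. Let $p$ be the lower left corner of the square of $\cQ_k$ that contains $(u,\theta u+v)$. Then $(p,\ell)$ is a $(\delta,s',t',Ck^2)$-incidence, with $C$ independent of the cover. In particular, $H(p\mid\ell)\ge s'k-\log(Ck^2)$. If $k_0$ is large, Theorem~\ref{thm:main} gives
\[
\log|\cQ_k|\ge H(p)=H(p\mid\ell)+I(p;\ell)\ge dk,\qquad d:=s'+\min\Big\{t',\frac{s'+t'}2,1\Big\}-2\eps.
\]
So the $d$-th powers of the side lengths in every such cover sum to at least $1$, and $\dim_HE\ge d$. Let $s'\to s$, $t'\to t$ and $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tubes} given Theorem~\ref{thm:main}]
Choose $Q\in\cP$ uniformly, and then $T\in\cT(Q)$ uniformly. Let $(u,u')$ and $(a,a')$ be the lower left corners of $Q$ and of the parameter square of $T$, so that $|u'-au-a'|\lesssim\delta$. We exchange the roles of points and lines by setting
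\[
p=\Big(\frac{a+1}3,-\frac{a'}3\Big),\qquad\ell=\Big(u,-\frac{u+u'}3\Big).
\]
Then $y-\theta x-v=(u'-au-a')/3$. The tubes that meet $Q$ and have slopes in an interval of length $r\ge\delta$ have their parameters in a ball of radius $O(r)$. Hence $(p,\ell)$ is a $(C\delta,s,t,C\delta^{-\eta})$-incidence for an absolute constant $C$. The logarithm of the number of tubes is at least $H(p)\ge\log M+I(p;\ell)$. Apply Theorem~\ref{thm:main} with $\eps/2$ in place of $\eps$, taking $\eta$ and $\delta_0$ small enough.
\end{proof}

\subsection{From uniform digits to mutual information}
Let $(p,\ell)$ be an $R^{-n}$-incidence. For integers $0\le b\le n$ and $c$, define
\[
z^b=y-\theta_bx,\qquad\gamma(c,b)=H_c(z^b\mid\theta_b,x_{c-b}).
\]
Here the superscript is an index. The variable $z^b$ is the height of $p$ in coordinates adapted to the slope $\theta_b$. The next lemma adds up the entropies of its digits, and allows $b$ to depend on the position $c$.

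\begin{lemma}\label{lem:information}
If $N\ge1$ and $0\le k\le b_1\le\dots\le b_N\le n$, then
\[
\sum_{c=k+1}^n\max_{1\le j\le N}\gamma(c,b_j)\le I(p;\ell_n)-I(p;\ell_k)+O(Nn).
\]
\end{lemma}

\begin{proof}
Let $k\le b\le b'\le n$. Since
\[
z^b-z^{b'}=(\theta_{b'}-\theta_b)x=(\theta_{b'}-\theta_b)x_{c-b}+O(R^{-c}),
\]
and $x_{c-b}$ determines $x_{c-b'}$, we get from \eqref{eq:stable} that
\[
H_c(z^b\mid\theta_{b'},x_{c-b})\le\gamma(c,b')+O(1).
\]
Put $F(c)=(\theta_b,x_{c-b},z^b_c)$, which determines $F(c-1)$. Then
\[
\gamma(c,b)-\gamma(c,b')-O(1)\le I(\theta_{b'};z^b_c\mid z^b_{c-1},\theta_b,x_{c-b})\le I\big(\theta_{b'};F(c)\mid F(c-1)\big).
\]
The right side is nonnegative, and its sum over $k<c\le n$ is $H(\theta_{b'}\mid F(k))-H(\theta_{b'}\mid F(n))$. Now $z^b=v+O(R^{-k})$, and $F(n)$ is a function of $(\theta_b,p)$. Therefore
\begin{equation}\label{eq:variation}
\sum_{c=k+1}^n\big(\gamma(c,b)-\gamma(c,b')\big)_+\le H(\theta_{b'}\mid\theta_b,v_k)-H(\theta_{b'}\mid\theta_b,p)+O(n).
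\end{equation}
Also $z^n=v+O(R^{-n})$, and $x_{c-n}=0$ for $c\le n$. So \eqref{eq:stable} gives
\begin{equation}\label{eq:last}
\sum_{c=k+1}^n\gamma(c,n)=H(v_n\mid v_k,\theta_n)+O(n).
\end{equation}
Set $b_0=k$ and $b_{N+1}=n$. For each $c$,
\[
\max_j\gamma(c,b_j)\le\gamma(c,n)+\sum_{j=0}^N\big(\gamma(c,b_j)-\gamma(c,b_{j+1})\big)_+ .
\]
Sum over $c$. By \eqref{eq:variation}, \eqref{eq:last} and the chain rule, the result is at most
\[
H(v_n\mid v_k,\theta_n)+H(\theta_n\mid\theta_k,v_k)-H(\theta_n\mid\theta_k,p)+O(Nn).
\]
The first two terms add up to $H(\ell_n)-H(\ell_k)$, and $H(\theta_n\mid\theta_k,p)=H(\theta_n\mid p)-H(\theta_k\mid p)$. The lemma now follows from \eqref{eq:I}.
\end{proof}

\subsection{Adding scales}
The geometric input is that branching of $x$ at position $a$ and of $\theta$ at position $b$ usually produces uniform digits at positions $a+b-1$ and $a+b$. It needs no non-concentration hypothesis.

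\begin{prop}\label{prop:key}
Let $(p,\ell)$ be an $R^{-n}$-incidence with $n\ge R^{15}$. For all but $O(n^2/R)$ pairs of integers $a,b\ge0$ with $a+b\le n$,
\[
\min\{\gamma(a+b-1,b),\gamma(a+b,b)\}\ge(1-3q_a-3r_b)m-O(1).
\]
\end{prop}

The combinatorial input counts the positions obtained in this way.

\begin{lemma}\label{lem:Mann}
Given $\alpha,\beta\in(0,1]$ and $\eps\in(0,1)$, there is $\sigma>0$ with the following property. Let $n\ge1$ and $A,B,W\subset\{0,\dots,n-1\}$. Suppose that
\begin{enumerate}
\item $A(u)\ge\alpha u-\sigma n$ and $B(u)\ge\beta u-\sigma n$ for all $0\le u\le n$;
\item there are at most $\sigma n^2$ pairs $(a,b)\in A\times B$ for which $a+b$ or $a+b+1$ lies in $[0,n)\setminus W$.
\end{enumerate}
Then $|W|\ge(\min\{\alpha+\beta,1\}-2\eps)n$.
\end{lemma}

It suffices to check the first hypothesis for integers $u$, since $A(u)=A(\lceil u\rceil)$ and likewise for $B$.

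\begin{proof}[Proof of Theorem~\ref{thm:main} given Proposition~\ref{prop:key} and Lemma~\ref{lem:Mann}]
We may assume that $\eps$ is small, and it is enough to prove the bound with $O(\eps)$ in place of $\eps$. Put
\[
\kappa=\min\Big\{t,\frac{s+t}2,1\Big\}-\eps>0,\qquad\lambda=t-\kappa>0,\qquad\beta=\min\{\lambda,1\}.
\]
Then $\min\{s+\beta,1\}\ge\kappa$. Let $\sigma$ be given by Lemma~\ref{lem:Mann} for $s,\beta,\eps$. Set $\zeta=\sigma\eps^2/3$, and choose $N$ with $(1-\zeta)^N\le\eps$. Take $m$ large in terms of all these parameters, and set $\eta=1/(2m)$.

Define $n$ by $R^{-n-1}<\delta\le R^{-n}$. If $\delta_0$ is small, then $n\ge R^{15}$, and $(p,\ell)$ is an $(R^{-n},s,t,2^n)$-incidence. Apply Lemma~\ref{lem:pigeonhole}. From now on we work with the conditioned pair, which is still an $R^{-n}$-incidence, and drop the primes. By Lemma~\ref{lem:pigeonhole}\eqref{it:transfer} and $I(p;\ell)\ge I(p;\ell_n)$, it suffices to show that
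\begin{equation}\label{eq:goal}
I(p;\ell_n)\ge(\kappa-O(\eps))mn.
\end{equation}

\step{Step 1. Choosing a starting scale.}
Let the integer $k\in[0,n]$ minimize $B(k)-\lambda k$, and put $n'=n-k$. Then $B(k)\le\lambda k$, so Lemma~\ref{lem:pigeonhole}\eqref{it:B} gives
\begin{equation}\label{eq:coarse}
I(p;\ell_k)\ge m(\kappa k-\eps n).
\end{equation}
If $n'\le\eps n$, this already implies \eqref{eq:goal}. Assume that $n'>\eps n$. For integers $0\le u\le n'$, the choice of $k$ gives $|B\cap[k,k+u)|\ge\lambda u$, and Lemma~\ref{lem:pigeonhole}\eqref{it:A} gives $A(u)\ge su-\sigma n'$. Thus the sets
\[
\tilde A=A\cap[0,n'),\qquad\tilde B=(B-k)\cap[0,n')
\]
satisfy the first hypothesis of Lemma~\ref{lem:Mann}, with $n'$ in place of $n$.

\step{Step 2. Counting uniform digits.}
Say that $b$ \emph{fills} $c$ if $\gamma(c,b)\ge(1-\eps)m$. Let $W$ be the set of integers $j\in[0,n')$ such that at least $\zeta n$ integers $b\in[k,n)$ fill $k+j-1$.

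Consider a pair $(a,b-k)\in\tilde A\times\tilde B$ for which some $j\in\{a+b-k,a+b-k+1\}$ lies in $[0,n')\setminus W$. By the definition of $W$, there are at most $2\zeta n^2$ such pairs in which $b$ fills $k+j-1$. In any other such pair, $a+b<n$ and $b$ fails to fill one of $a+b-1$ and $a+b$. Since $m$ is large, either $(a,b)$ is one of the exceptions in Proposition~\ref{prop:key}, or $q_a+r_b\ge\eps/6$. By Lemma~\ref{lem:pigeonhole}\eqref{it:guess}, the total number of pairs is therefore at most
\[
2\zeta n^2+O\Big(\frac{n^2}R+\frac{n^2}{\eps\sqrt m}\Big)\le3\zeta n^2\le\sigma(n')^2 .
\]
Lemma~\ref{lem:Mann} now gives $|W|\ge(\kappa-2\eps)n'$.

\step{Step 3. Summing the digits.}
Choose integers $b_1,\dots,b_N\in[k,n)$ uniformly and independently. For $j\in W$, the probability that none of them fills $k+j-1$ is at most $(1-\zeta)^N\le\eps$. So some choice fills at least $(1-\eps)|W|$ of these positions, and all but at most two of them lie in $(k,n]$. After ordering the $b_j$, Lemma~\ref{lem:information} gives
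\[
I(p;\ell_n)-I(p;\ell_k)\ge(1-\eps)m\big((1-\eps)|W|-2\big)-O(Nn)\ge m(\kappa n'-O(\eps n)),
\]
because $m\ge N/\eps$. Adding \eqref{eq:coarse} proves \eqref{eq:goal}.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sec:key}

We start with a model case. In it the slope $\Theta$ is almost independent of the point $(X,Y)$, and the abscissa $X$ is almost independent of the line $(\Theta,V)$. We then show that every random incidence looks like this model at most pairs of scales.

\begin{lemma}\label{lem:model}
Let $X,\Theta\in[0,1)$, $Y,V\in\R$ and $D$ be random variables with finitely many values. Suppose that
\[
|Y-\Theta X-V|\lesssim R^{-6},\qquad I(\Theta;X,Y\mid D)+I(X;\Theta,V\mid D)\lesssim R^{-12}.
\]
Then, for $c\in\{-1,0\}$,
\[
H_c(Y\mid D)\ge\big(1-3G(X_1\mid D)-3G(\Theta_1\mid D)\big)m-O(1).
\]
\end{lemma}

\begin{proof}
Let $U$ be uniform on $[0,1]$ and independent of everything else. All densities below are conditional on $D$, and all expectations include an average over $D$. Let $f_X$ and $f_{X,\Theta}$ be the densities of $Y+U$ given $X$ and given $(X,\Theta)$. Let $g_\Theta$ and $g_{X,\Theta}$ be the densities of $V+U$ given $\Theta$ and given $(X,\Theta)$.

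By the chain rule, each of $I(\Theta;Y\mid X,D)$, $I(X;V\mid\Theta,D)$ and $I(X;\Theta\mid D)$ is $\lesssim R^{-12}$. Pinsker's inequality, applied to the first two, gives
\[
\EE\|f_{X,\Theta}-f_X\|_1+\EE\|g_{X,\Theta}-g_\Theta\|_1\lesssim R^{-6}.
\]
Translating the density of $U$ by $h$ changes it by at most $2|h|$ in $L^1$, so $\|f_{X,\Theta}-\tau_{\Theta X}g_{X,\Theta}\|_1\lesssim R^{-6}$. Hence
\begin{equation}\label{eq:edge}
\EE\|f_X-\tau_{\Theta X}g_\Theta\|_1\lesssim R^{-6}.
\end{equation}
The norm here is a function of $(X,\Theta,D)$ bounded by $2$. By Pinsker's inequality for $I(X;\Theta\mid D)$, the bound \eqref{eq:edge} remains true if $X$ and $\Theta$ are drawn independently given $D$.

Now draw $X,X',\Theta,\Theta'$ independently given $D$, with the conditional laws of $X,X,\Theta,\Theta$. Put $h=(X-X')(\Theta-\Theta')$. In the list
\[
f_X,\qquad\tau_{\Theta X}\,g_\Theta,\qquad\tau_{\Theta(X-X')}f_{X'},\qquad\tau_{\Theta(X-X')+\Theta'X'}\,g_{\Theta'},\qquad\tau_hf_X,
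\]
consecutive functions are at expected $L^1$-distance $\lesssim R^{-6}$. Indeed, these four bounds are \eqref{eq:edge} for $(X,\Theta)$, $(X',\Theta)$, $(X',\Theta')$ and $(X,\Theta')$. By Markov's inequality, $\|f_X-\tau_hf_X\|_1\le R^{-5}$ with probability $1-O(1/R)$.

If $|X-X'|<1/R$, then $X_1$ is one of three values determined by $X'$. This has probability at most $3G(X_1\mid D)$, and likewise for $\Theta$. If neither event occurs, then $R^{-2}\le|h|\le1$. So $f_X$ satisfies the hypothesis of Lemma~\ref{lem:translation} with probability at least
\[
1-3G(X_1\mid D)-3G(\Theta_1\mid D)-O(1/R).
\]
Averaging the conclusion of that lemma over $(X,D)$ gives the required lower bound for $H_c(Y+U\mid X,D)$. Finally, by \eqref{eq:stable},
\[
H_c(Y\mid D)\ge H_c(Y\mid X,D)\ge H_c(Y+U\mid X,D)-O(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Put $K=14$. After discarding $O(n)$ pairs, we may assume that $K\le a+b\le n-K$. Along with $z^b=y-\theta_bx$ we use $w^a=v+\theta x_a$, the height of the line above $x_a$. The two are related by
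\begin{equation}\label{eq:zw}
z^b-w^a+\theta_bx_a=(\theta-\theta_b)(x-x_a)+(y-\theta x-v).
\end{equation}

\step{Step 1. Avoiding the grid.}
Let $\mathcal E_{a,b}$ be the event that $z^b$ or $w^a$ lies within $3R^{-a-b}$ of the grid $R^{K-a-b}\Z$. Adding a constant $\xi$ to both $y$ and $v$ adds $\xi$ to every $z^b$ and $w^a$. It leaves $q_a$ and $r_b$ unchanged, and changes each $\gamma(c,b)$ by $O(1)$, by \eqref{eq:stable}. Averaged over $\xi\in[0,1)$, the probability of $\mathcal E_{a,b}$ is at most $12R^{-K}$. So we may assume that $\sum_{a,b}\PP(\mathcal E_{a,b})\lesssim R^{-14}n^2$. After discarding $O(n^2/R)$ pairs, we have
\begin{equation}\label{eq:boundary}
\PP(\mathcal E_{a,b})\le R^{-13}.
\end{equation}

\step{Step 2. Independence at most pairs of scales.}
For all $a,b\ge0$ define
\[
\bP(a,b)=(x_a,\theta_b,z^b_{a+b-K}),\qquad\bL(a,b)=(x_a,\theta_b,w^a_{a+b-K}).
\]
Then $\bP(a+1,b)$ determines $\bP(a,b)$, and $\bL(a,b+1)$ determines $\bL(a,b)$. For fixed $b$, the entropy $H(\theta_{b+K}\mid\bP(a,b))$ is thus nonincreasing in $a$, and it lies in $[0,Km]$. By telescoping,
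\[
\sum_{a\ge0}I\big(\theta_{b+K};\bP(a+2K,b)\mid\bP(a,b)\big)\le2K^2m.
\]
In the same way, for fixed $a$,
\[
\sum_{b\ge0}I\big(x_{a+K};\bL(a,b+2K)\mid\bL(a,b)\big)\le2K^2m.
\]
We discard the pairs for which either summand exceeds $R^{-13}$. Their number is $\lesssim mnR^{13}\le n^2/R$, because $n\ge R^{15}$.

Fix one of the remaining pairs $(a,b)$. Write $\bP=\bP(a,b)$, $\bP^+=\bP(a+2K,b)$, $\bL=\bL(a,b)$ and $\bL^+=\bL(a,b+2K)$.

\step{Step 3. Passing to a common cell.}
Let $D=(\bP,\bL)$. By \eqref{eq:zw}, the number $z^b_{a+b+K}+\theta_bx_a$, which is a function of $\bP^+$, is within $3R^{-a-b}$ of $w^a$. So $D$ has at most two values given $\bP^+$, and it agrees with a function of $\bP^+$ outside $\mathcal E_{a,b}$. The same holds with $\bL^+$ in place of $\bP^+$, since $w^a_{a+b+K}-\theta_bx_a$ is within $3R^{-a-b}$ of $z^b$. By \eqref{eq:boundary} and Fano's inequality, $H(D\mid\bP^+)$ and $H(D\mid\bL^+)$ are $\lesssim R^{-12}$. Therefore
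\begin{align*}
I(\theta_{b+K};\bP^+\mid D)&=H(\theta_{b+K}\mid D)-H(\theta_{b+K}\mid\bP^+,D)\\
&\le H(\theta_{b+K}\mid\bP)-H(\theta_{b+K}\mid\bP^+)+H(D\mid\bP^+)\lesssim R^{-12}.
\end{align*}
In the same way, $I(x_{a+K};\bL^+\mid D)\lesssim R^{-12}$.

\step{Step 4. Rescaling.}
Set
\begin{align*}
X&=R^a(x_{a+K}-x_a),&Y&=R^{a+b}z^b_{a+b+K},\\
\Theta&=R^b(\theta_{b+K}-\theta_b),&V&=R^{a+b}(w^a_{a+b+K}-\theta_bx_a).
\end{align*}
By \eqref{eq:zw} and $a+b\le n-K$, we have $|Y-\Theta X-V|\lesssim R^{-K}$. The pair $(X,Y)$ is a function of $\bP^+$, and $(\Theta,V)$ is a function of $\bL^+$. Also $X$ is a function of $x_{a+K}$, and $\Theta$ is a function of $\theta_{b+K}$. By Step 3, Lemma~\ref{lem:model} applies.

Outside $\mathcal E_{a,b}$, the variable $D$ agrees with a function of $\bL^+$, and $\bL^+$ is a function of $(x_a,\ell)$. So any guess of $X_1=R^a(x_{a+1}-x_a)$ from $D$ yields a guess of $x_{a+1}$ from $(x_a,\ell)$, and
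\[
G(X_1\mid D)\le q_a+R^{-13}.
\]
Similarly $G(\Theta_1\mid D)\le r_b+R^{-13}$, since $\bP^+$ is a function of $(\theta_b,p)$. For $c\in\{-1,0\}$, the variable $D$ determines $\theta_b$ and $x_{a+c}$. Hence
\[
\gamma(a+b+c,b)\ge H_{a+b+c}(z^b\mid D)=H_c(Y\mid D)\ge(1-3q_a-3r_b)m-O(1).\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:Mann}}\label{sec:Mann}

We slide $B$ to the right across $A$, and let each element of $B$ drop into the first gap that it meets. This creates no new sums. We stop when few elements of $B$ remain. The enlarged set $A$ then has density almost $\min\{\alpha+\beta,1\}$, and one of its translates is almost contained in $W$.

In this section, implicit constants may depend on $\alpha$ and $\beta$. A \emph{run} of a set of integers is a maximal block of consecutive elements.

\begin{proof}[Proof of Lemma~\ref{lem:Mann}]
Put $\kappa=\min\{\alpha+\beta,1\}$ and $\rho=\sqrt\sigma$, where $\sigma$ is small in terms of $\alpha,\beta,\eps$. Suppose for contradiction that $|W|<(\kappa-2\eps)n$. Call a pair of integers \emph{bad} if its sum lies in $[0,n)\setminus W$.

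\step{Step 1. Two reductions.}
Take an integer $L\ge1/\sigma$. Replace $n$ by $Ln$, and each $S\in\{A,B,W\}$ by $\{Lj+i:j\in S,\ 0\le i<L\}$. The counting functions are rescaled and linearly interpolated, so the first hypothesis and the bound on $|W|$ persist. Now $\sigma n\ge1$, and each of $A$ and $B$ has at most $\sigma n$ runs. Since $\lfloor(La+i+Lb+i')/L\rfloor\in\{a+b,a+b+1\}$ for $0\le i,i'<L$, the second hypothesis shows that the new $A\times B$ contains at most $\sigma n^2$ bad pairs.

Let the integer $d\in[0,n]$ maximize $(\kappa-\eps)d-W(d)$. The maximum exceeds $\eps n$, so $d\ge\eps n$. By maximality,
\begin{equation}\label{eq:sparse}
|W\cap[b,d)|\le(\kappa-\eps)(d-b)\qquad\text{for all integers }0\le b\le d.
\end{equation}
Delete from $B$ all elements that are at least $(1-\eps/2)d$. For $u\le d$ this does not affect $B\cap[0,(1-\eps/2)u)$, so
\begin{equation}\label{eq:joint}
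A(u)+B(u)\ge(\kappa-\eps/2)u-2\sigma n,\qquad0\le u\le d.
\end{equation}

\step{Step 2. Sliding.}
For small $\sigma$ we have $A(\rho n)\ge\alpha\rho n/2$ and $B(\rho n)\ge\beta\rho n/2$. The differences between these elements of $A$ and $B$ take at most $3\rho n$ values. So there is an integer $e_0$ with $|e_0|\le\rho n$ and
\[
|A\cap(B+e_0)|\ge\mu:=\alpha\beta\rho n/12.
\]
Starting from $A_{e_0-1}=A$ and $B_{e_0-1}=B$, define subsets of $\Z$ by
\[
A_e=A_{e-1}\cup(B_{e-1}+e),\qquad B_e=B_{e-1}\cap(A_{e-1}-e),\qquad e\ge e_0.
\]
They have three properties.
\begin{itemize}
\item[(a)] $A_e\times B_e$ contains at most $\sigma n^2$ bad pairs. Indeed, apply the identity
\[
1_S*1_T=1_{S\cup T}*1_{S\cap T}+1_{S\setminus T}*1_{T\setminus S}
\]
with $S=A_{e-1}$ and $T=B_{e-1}+e$. It shows that $1_{A_e}*1_{B_e}\le1_{A_{e-1}}*1_{B_{e-1}}$.
\item[(b)] The map $b\mapsto b+e$ is a bijection from $B_{e-1}\setminus B_e$ to $A_e\setminus A_{e-1}$; we say that such a $b$ \emph{lands} at $b+e$. For every $b\in B_{e-1}$, all of $b+e_0,\dots,b+e$ belong to $A_e$. Both claims are immediate from the definition.
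\item[(c)] $|B_{e-1}\setminus B_e|\le2\sigma n$ for $e>e_0$. Indeed, $B_{e-1}+e-1\subset A_{e-1}$, so each new element of $A_e$ immediately follows a run of $A_{e-1}$. In particular, the number of runs does not increase, and $A_{e_0}$ has at most $2\sigma n$ runs.
\end{itemize}
By (b), $|A_e|\le2n$ for all $e$, whereas $|A_e|>e-e_0$ as long as $B_{e-1}$ is nonempty. So $B_e$ is eventually empty. Since $|B_{e_0}|\ge\mu$, there is a last $e\ge e_0$ with $|B_e|\ge\mu$. Fix this $e$. By (c),
\[
\mu\le|B_e|\le\mu+2\sigma n\lesssim\rho n.
\]

\step{Step 3. The enlarged set is dense.}
We claim that
\begin{equation}\label{eq:dense}
A_e(u)\ge(\kappa-\eps/2)u-O(\rho n)\qquad\text{for all integers }0\le u\le d.
\end{equation}
Let $u'$ be the least integer in $[0,u]$ such that $A_e$ contains every integer of $[u',u)$. If $u'=0$, the claim is clear because $\kappa\le1$. Otherwise $u'-1\notin A_e$. By (b), every $b\in B\setminus B_e$ with $0\le b+e_0<u'$ has then landed in $[0,u')$. There are at least $B(u')-|e_0|-|B_e|$ such elements, and they land at distinct points outside $A$. Hence
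\[
A_e(u)\ge A(u')+B(u')-O(\rho n)+(u-u').
\]
Now \eqref{eq:dense} follows from \eqref{eq:joint} and $\kappa\le1$.

\step{Step 4. Conclusion.}
By (a), some $b\in B_e$ forms a bad pair with at most $\sigma n^2/\mu\lesssim\rho n$ elements of $A_e$. By \eqref{eq:dense},
\[
|W\cap[b,d)|\ge A_e(d-b)-O(\rho n)\ge(\kappa-\eps/2)(d-b)-O(\rho n).
\]
Comparing with \eqref{eq:sparse} gives $\eps(d-b)\lesssim\rho n$. But $d-b\ge\eps d/2\ge\eps^2n/2$, by the deletion in Step 1. Thus $\eps^3\lesssim\sqrt\sigma$, which is false if $\sigma$ is small enough.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main}, \ref{thm:Furstenberg} and~\ref{thm:tubes}.

\end{document}
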